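\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\calH{\mathcal{H}}
\newcommand\eps{\varepsilon}
\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\begin{center}
{\LARGE On the failure of the Euler--Lagrange equation\\[1mm]
for minimizers in nonlinear elasticity\\[5mm]}
{Claude. Autonomous unpublished manuscript}\\[5mm]
\begin{minipage}[c]{0.8\textwidth}\small
We study the elastic energy $I[u]=\int W(Du)dx$ in three dimensions, where $W$ is polyconvex and blows up as the determinant tends to zero. We show that its minimizers need not satisfy the weak form of the Euler--Lagrange equation. This gives a negative answer to Problem~5 in Ball's list of open problems in elasticity. For a class of homogeneous materials which includes $W(F)=|F|^8+216/\det F$, we construct a smooth body diffeomorphic to a ball and smooth injective boundary data such that the Piola--Kirchhoff stress of every minimizer is not integrable near any point of a set of Hausdorff dimension larger than one. For the model energies the same happens in every domain, with affine boundary data and a smooth dead load.
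\end{minipage}
\end{center}

\section{Introduction}

The existence theory of nonlinear elasticity rests on the work of Ball \cite{Ball1977}. Let $\Omega\subset\R^3$ be the reference configuration, and let $W$ be an energy density which is infinite if $\det F\le0$ and blows up as $\det F\to0^+$. If $W$ is polyconvex and sufficiently coercive, then
\begin{equation}\label{eqI}
I[u]=\int_\Omega W(Du)\,dx
\end{equation}
has a minimizer among the deformations with given boundary values. One expects a minimizer to be in equilibrium, that is, to solve the Euler--Lagrange equation in its weak form,
\begin{equation}\label{eqEL}
\int_\Omega DW(Du):D\varphi\,dx=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega;\R^3).
\end{equation}
The usual derivation breaks down, because $u+t\varphi$ may reverse orientation however small $t$ is. Problem~5 in Ball's survey \cite{Ball2002} asks to prove or disprove that, under reasonable growth conditions on $W$, minimizers satisfy (\ref{eqEL}).

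The standard way around the constraint on the determinant is to replace sums by compositions. Conti and Dolzmann \cite{ContiDolzmann2015} used this idea to construct recovery sequences. They obtained relaxation and existence theorems for energies comparable to $|F|^p+\theta(\det F)$. At the level of the first variation, compositions lead to two substitutes for (\ref{eqEL}): the equilibrium equation for the Cauchy stress, and the conservation law for the energy-momentum tensor. Both hold for minimizers under mild assumptions, see \cite[Th.~2.4]{Ball2002} and \cite{BaumanOwenPhillips1991}. Equation (\ref{eqEL}) itself holds for Lipschitz minimizers whose Jacobian is bounded away from zero, and it has an analogue in second-gradient models \cite{HealeyKroemer2009}.

In the negative direction, Ball and Mizel \cite{BallMizel1985} found one-dimensional problems whose minimizers violate the Euler--Lagrange equation. Their integrands depend explicitly on $x$ and $u$. In elasticity there are examples of the related Lavrentiev phenomenon, in which the infimum of $I$ depends on the function space. They are due to Foss, Hrusa and Mizel \cite{FossHrusaMizel2003} for a planar sector, to Almi, Kr\"omer and Molchanova \cite{AlmiKroemerMolchanova2024} for bodies in self-contact, and to Barchiesi, Henao, Mora-Corral and Rodiac \cite{BHMR2026} for the neo-Hookean energy. An energy gap between regular and singular deformations does not by itself decide whether the singular minimizers solve (\ref{eqEL}). We are not aware of an earlier counterexample to (\ref{eqEL}) for a three-dimensional elastic material.

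In this paper we show that the answer to Ball's problem is negative. The counterexample concerns the pure displacement problem without forces, for a smooth body diffeomorphic to a ball and boundary data which extend to a diffeomorphism, see Theorem~\ref{theomain} below. The energy density can be homogeneous, isotropic, frame indifferent, real analytic and strictly polyconvex, and it can be taken from the class studied in \cite{ContiDolzmann2015}. All deformations of finite energy are H\"older continuous and injective almost everywhere. Nevertheless the stress $DW(Du)$ of every minimizer is not locally integrable. For a second body the equilibrium equations have no weak solution of finite energy at all, although minimizers exist (Theorem~\ref{theonosol}). If a smooth dead load is allowed, then the domain can be arbitrary and the boundary data affine (Theorem~\ref{theoload}).

The new ingredient is that integrability of the stress has a topological consequence: the deformation is invertible over almost every plane of the deformed configuration. The proof combines an interpolation inequality with an oscillation argument on spheres, of the type used by \v{S}ver\'ak \cite{Sverak1988}. We set this against the classical fact that the exterior of a knot admits a map of degree one onto a solid torus. Sobolev maps with topologically nontrivial fibers were constructed by Kangasniemi and Onninen \cite{KangasniemiOnninen2022}, following an example of Bing. The collapse of a surface onto a curve, and the range of exponents in which it has finite energy, appear in \cite{AlmiKroemerMolchanova2024}.

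Notation: $B(x,r)$ is the open ball in $\R^3$, $B_r=B(0,r)$, and $\calH^s$ is the Hausdorff measure. We write $y=(y',y_3)$, denote by $Z=\{y'=0\}$ the vertical axis, and set $\pi(y)=(|y'|,y_3)\in\R^2$. Further $\Pi_t=\{y\in\R^3:y_1=t\}$. Maps in $W^{1,p}$ with $p>3$ are identified with their continuous representatives. A continuum is a nonempty compact connected set.

\section{Main results}

\subsection{Minimizers which are not weak solutions}
We consider energy densities of the form
\begin{equation}\label{eqW}
W(F)=W_0(F)+\theta(\det F)\ \text{ if }\det F>0,\qquad W(F)=\infty\ \text{ otherwise},
\end{equation}
where $W_0\in C^1(\R^{3\times3})$ and $\theta\in C^1((0,\infty))$ are nonnegative. We assume that for some $c\ge1$
\begin{equation}\label{eqW0}
\begin{aligned}
W_0(F)&\ge \tfrac1c\big(|F|^p+|\cof F|^m\big)-c,\\
W_0(F)+|DW_0(F)|&\le c\big(|F|^p+|\cof F|^m\big)+c,
\end{aligned}
\end{equation}
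and
\begin{equation}\label{eqtheta}
\tfrac1c\, t^{-a-1}\le-\theta'(t)\le c\,t^{-a-1}\qquad\text{for }0<t\le \tfrac1c,
\end{equation}
with exponents
\begin{equation}\label{eqexp}
p>3,\qquad 2<m\le p,\qquad \frac1{m-2}<a<\frac p{p-2}.
\end{equation}
If $I[u]<\infty$, then the Piola--Kirchhoff stress
\[
DW(Du)=DW_0(Du)+\theta'(\det Du)\cof Du
\]
is defined almost everywhere. Its singular set is the relatively closed set
\[
\Sigma(u)=\{x\in\Omega:\ DW(Du)\notin L^1(\Omega\cap B(x,r))\text{ for every }r>0\}.
\]
If $\Sigma(u)\neq\emptyset$, then $u$ is not a weak solution. Indeed, for any $x\in\Sigma(u)$ there is a test function, linear near $x$, for which the integrand in (\ref{eqEL}) is not integrable.

\begin{theorem}\label{theomain}
Let $W$ obey (\ref{eqW}--\ref{eqexp}) and let $K\ge0$. There are a smooth bounded domain $\Omega\subset\R^3$, diffeomorphic to a ball, and an orientation-preserving diffeomorphism $u_0$ of $\overline\Omega$ onto its image with the following property. Every $u\in X=u_0+W^{1,p}_0(\Omega;\R^3)$ with $I[u]\le\inf_XI+K$ satisfies
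\begin{equation}\label{eqconcl}
\calH^{2-3/p}(\Sigma(u))>0.
\end{equation}
In particular, if $W$ is polyconvex, then $I$ has minimizers in $X$, and none of them satisfies the Euler--Lagrange equation (\ref{eqEL}).
\end{theorem}
\begin{proof}
Let $w$, $\eps$ and $U$ be as in Lemma~\ref{lemmaconstr} below. For $L\ge8$ let $\Omega'$ be a test tube of length $L$. By this we mean a smooth domain of revolution about $Z$ which is bounded by a sphere and contained in $\{|y'|<2,\ -3<y_3<L+2\}$, and whose part below height $L$ is obtained by rotating a convex set. This convex set is the rectangle $(\eps,2)\times[-2,L)$ with a rounded lower end. The tube is closed above height $L$. We set
\[
\Omega=w^{-1}(\Omega').
\]
Then $\Omega$ agrees with $\Omega'$ outside $B_1$, while inside $B_1$ its hole is knotted.

Since $\R^3\setminus\Omega'\subset U$, the map $w$ is a diffeomorphism from a neighborhood of $\R^3\setminus\Omega$ onto a neighborhood of $\R^3\setminus\Omega'$. Hence $\partial\Omega$ is a smooth sphere. By Alexander's theorem $\overline\Omega$ and $\overline{\Omega'}$ are smooth balls. By \cite{Smale1959} the map $w|_{\partial\Omega}$ extends to an orientation-preserving diffeomorphism $u_0:\overline\Omega\to\overline{\Omega'}$.

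We have $w\in X$, and Lemma~\ref{lemmaconstr}(i) gives $I[w]\le CL$. Here and below $C$ does not depend on $L$. Let $u\in X$ obey $I[u]\le\inf_XI+K$, and extend it by $w$ to $\R^3$. Then $\|Du-Dw\|_{L^p}^p\le C(L+K)$. Every point of $\Omega$ is within distance $2$ of a point where $u-w$ vanishes, so Morrey's inequality yields
\begin{equation}\label{eqdispl}
|u(x)-x|\le2+C(L+K)^{1/p}\le L/4\qquad\text{for all }x\in\R^3,
\end{equation}
provided that $L$ is large. We fix such an $L$.

Assume that (\ref{eqconcl}) fails. By Lemma~\ref{lemmaplanes} there is $t\in(-\eps,\eps)$ such that $u$ has a continuous inverse $v$ on $\Pi_t$. The set
\[
D=\overline{\Omega'}\cap\Pi_t\cap\{y_2>0,\ y_3\le L/2\}
\]
is a closed disc, since $\pi$ maps it homeomorphically onto a convex set. Its boundary consists of an arc in $\partial\Omega'$, on which $v=w^{-1}$, and a segment $\sigma$ at height $L/2$.

Since $u$ maps the exterior of $\overline\Omega$ to the exterior of $\overline{\Omega'}$, we have $v(D)\subset\overline\Omega$. By (\ref{eqdispl}), $v_3\le3L/4$ on $D$. Therefore $w(v(D))\subset\overline{\Omega'}\cap\{y_3<L\}$, and this set does not meet $Z$. It follows that the loop $\gamma=v|_{\partial D}$ is contractible in $\R^3\setminus w^{-1}(Z)$.

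On the other hand, $w\circ\gamma$ is the identity on $\partial D\setminus\sigma$. On $\sigma$ we have $v_3\ge L/4\ge2$, so that $w(v(\sigma))=v(\sigma)\subset\{y_3>1\}$. Hence $w\circ\gamma$ lies in $U\setminus Z$, and $\pi\circ w\circ\gamma$ winds once around $(\frac12,0)$. This contradicts Lemma~\ref{lemmaconstr}(iii) and proves (\ref{eqconcl}).

For polyconvex $W$ the existence of minimizers follows from \cite{Ball1977}.
\end{proof}

\begin{remark}
For rank-one convex $W$ the theorem implies that additive variations of a minimizer $u$ are not admissible. Indeed, there are $\phi\in C_c^\infty(\Omega)$ and $i$ such that $\varphi=\phi e_i$ obeys $DW(Du):D\varphi\notin L^1$. Convexity along rank-one lines gives
\[
t\,|DW(Du):D\varphi|\le W(Du+tD\varphi)+W(Du-tD\varphi).
\]
Hence $I[u+t\varphi]+I[u-t\varphi]=\infty$ for every $t>0$.
\end{remark}

If one does not ask that the data extend to a diffeomorphism of the whole body, then the restriction on the energy can be dropped.

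\begin{theorem}\label{theonosol}
Let $W$ obey (\ref{eqW}--\ref{eqexp}). There are a smooth bounded domain $\Omega\subset\R^3$ and a map $u_0\in W^{1,p}(\Omega;\R^3)$ with $I[u_0]<\infty$, which is a smooth embedding near $\partial\Omega$, such that (\ref{eqconcl}) holds for every $u\in u_0+W^{1,p}_0(\Omega;\R^3)$ with $I[u]<\infty$. In particular, (\ref{eqEL}) has no solution of finite energy with these boundary values.
\end{theorem}
\begin{proof}
Let $\Omega'$ be the smooth solid torus obtained by rotating the rectangle $(\eps,2)\times[-2,2]$ with both ends rounded. Set $\Omega=w^{-1}(\Omega')$ and $u_0=w$, and extend $u$ by $w$.

If (\ref{eqconcl}) fails, then by Lemma~\ref{lemmaplanes} the map $u$ has a continuous inverse $v$ on the disc $D=\overline{\Omega'}\cap\Pi_t\cap\{y_2>0\}$ for some $t\in(-\eps,\eps)$. As above, $v(D)\subset\overline\Omega\subset\R^3\setminus w^{-1}(Z)$, and $w\circ v$ is the identity on $\partial D$. This contradicts Lemma~\ref{lemmaconstr}(iii).
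\end{proof}

\subsection{Arbitrary domains and dead loads}
The shape of the body plays no role once forces are present.

\begin{theorem}\label{theoload}
Let $W$ obey (\ref{eqW}--\ref{eqexp}) with $W_0(F)=|F|^p+\mu|\cof F|^m$ for some $\mu\ge0$. Let $\Omega\subset\R^3$ be any nonempty bounded open set. There are a diagonal matrix $A$ with $\det A=1$ and a load $f\in C_c^\infty(\Omega;\R^3)$ such that (\ref{eqconcl}) holds for every minimizer of
\[
E[u]=I[u]-\int_\Omega f\cdot u\,dx
\]
in $Ax+W_0^{1,p}(\Omega;\R^3)$. If $\theta$ is convex, then minimizers exist.
\end{theorem}
\begin{proof}
We may assume $\overline{B_r}\subset\Omega$ for some $r>0$. We take $w$ from Lemma~\ref{lemmaconstr} and replace it by $rw(\cdot/r)$. By property (iv) there are $\delta>0$ and loops $\gamma_\pm$ with nonzero linking number such that $\pm w_1>2\delta$ on $\gamma_\pm$.

The field $T=p|\nabla w_1|^{p-2}\nabla w_1\in L^{p'}(\Omega)$ is constant outside $B_r$. Given $\eta>0$, we choose a mollification $T_\eta$ with $\|T_\eta-T\|_{L^{p'}}\le\eta$ and $f_0=-\Div T_\eta\in C_c^\infty(\Omega)$. Let
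\[
J[\zeta]=\int_\Omega\big(|\nabla\zeta|^p-f_0\zeta\big)\,dx.
\]
By uniform convexity of the $p$-th power, every $\xi\in W^{1,p}_0(\Omega)$ obeys
\[
J[w_1+\xi]-J[w_1]\ge c_p\|\nabla\xi\|_{L^p}^p-\eta\|\nabla\xi\|_{L^p}.
\]
By Morrey's inequality we can therefore fix $\eta$ so small that
\begin{equation}\label{eqclose}
J[w_1+\xi]\le J[w_1]+\eta\quad\text{implies}\quad\|\xi\|_{L^\infty}<\delta.
\end{equation}

We set $A=\diag(\ell,\ell^{-1/2},\ell^{-1/2})$ and $f=\ell^{p-1}f_0e_1$. Since $\det A=1$, $|\cof A|\le C\ell^{1/2}$ and $m\le p$, we have $\ell^{-p}E[Aw]\to J[w_1]$ as $\ell\to\infty$. We fix $\ell$ with $\ell^{-p}E[Aw]\le J[w_1]+\eta$. If $u$ is a minimizer, then
\[
J[u_1/\ell]\le\ell^{-p}E[u]\le J[w_1]+\eta.
\]
We extend $u$ by $Ax$ and conclude from (\ref{eqclose}) that $\pm u_1>\ell\delta$ on $\gamma_\pm$.

Assume that (\ref{eqconcl}) fails. By Lemma~\ref{lemmaplanes} there is $t$ with $|t|<\ell\delta$ such that $S=u^{-1}(\Pi_t)\cup\{\infty\}$ is a topological two-sphere in $S^3=\R^3\cup\{\infty\}$. Then $H_1(S^3\setminus S)=0$, see \cite[Prop.~2B.1]{Hatcher2002}. Hence $\gamma_+$ bounds a chain in its own component of $S^3\setminus S$. This component is contained in $\{u_1>t\}$ and does not meet $\gamma_-$. The linking number therefore vanishes, a contradiction.

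For convex $\theta$ the function $W$ is polyconvex, and existence follows from \cite{Ball1977}.
\end{proof}

\subsection{Examples}
The simplest energies covered by the three theorems are
\[
W(F)=|F|^p+\frac{\kappa}{(\det F)^{a}},\qquad \kappa>0,\quad p>4,\quad \frac2{p-4}<a<\frac p{p-2}.
\]
Since $|\cof F|\le|F|^2$, condition (\ref{eqW0}) holds with $m=p/2$. The value $a=1$ is allowed for every $p>6$. For instance,
\[
W(F)=|F|^8+\frac{216}{\det F}
\]
is isotropic, frame indifferent and strictly polyconvex, and attains its minimum exactly on $SO(3)$. These energies satisfy the assumptions of the existence theorem in \cite{ContiDolzmann2015}. They also obey
\[
|DW(F)F^T|+|F^TDW(F)|\le C(W(F)+1).
\]
By \cite[Th.~2.4]{Ball2002}, the minimizers in Theorem~\ref{theomain} therefore solve the equations for the Cauchy stress and for the energy-momentum tensor. These two equations together do not imply (\ref{eqEL}).

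Every exponent $p>3$ occurs if the energy also depends on the cofactor. One can take
\[
W(F)=|F|^p+|\cof F|^p+\frac{\kappa}{(\det F)^{a}},\qquad\frac1{p-2}<a<\frac p{p-2}.
\]
Theorems~\ref{theomain} and \ref{theonosol} apply more generally to polyconvex Ogden materials with exponents larger than one whose leading exponents obey (\ref{eqexp}).

Both bounds on $a$ are used in the proof. Our results say nothing about a logarithmic singularity of $\theta$, about energies which are so coercive that all admissible deformations are homeomorphisms, or about planar elasticity.

\subsection{Strategy of the proof}
A deformation of finite energy with injective boundary values is injective almost everywhere, but it can still crush a surface onto a curve. A model for one side of such a surface is
\[
(d,\phi,t)\mapsto(d^\beta\cos\phi,\ d^\beta\sin\phi,\ t),\qquad d>0.
\]
Its principal stretches are of order $d^{\beta-1}$, $1$ and $d^\beta$. The energy is finite if $p(1-\beta)<1$ and $a(2\beta-1)<1$. Such a $\beta$ exists precisely when $a<p/(p-2)$. The volumetric part of the stress is larger than the volumetric energy by the factor $d^{-\beta}$. For $a>1/(p-2)$ it is not integrable, whichever admissible $\beta$ one takes.

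Since the structure of a minimizer is unknown, this observation has to be made independent of any ansatz. The stress controls $(\det Du)^{-a}|(Du)^{-1}|$. Interpolating with the energy, we find that wherever the stress is integrable the inverse deformation has its gradient in $L^q$ for some $q>2$. The values with more than one preimage then form a set of zero length, and almost every plane misses this set. This part is carried out in Section~\ref{secstress}.

It remains to find data for which a collapse cannot be avoided. In Section~\ref{secconstr} we construct a map of finite energy which straightens a trefoil knot. It crushes a two-dimensional spine of the knot exterior onto a circle. In Theorem~\ref{theomain} the body is a long tube, closed at one end, whose hole is knotted near the other end, and the data straighten the hole. A deformation which is invertible over a generic plane can achieve this only by sliding the knot off the far end of the hole, at a cost of order $L^p$. With a collapse the cost is of order $L$.

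\section{Construction of a deformation which unties a knot}
\label{secconstr}
The construction uses the fibration of the trefoil, which we recall in Appendix~\ref{apptrefoil}.

\begin{lemma}\label{lemmaconstr}
Let $p>3$ and $0<a<p/(p-2)$. There are $\eps\in(0,\frac14)$ and a map $w\in W^{1,p}_\loc(\R^3;\R^3)$ with the following properties, where $U=\{|y'|<2\eps\}\cup\{|y|>1\}$.
\begin{enumerate}
\item[(i)] $w(x)=x$ for $|x|\ge1$ and $w(B_1)\subset B_1$. The Jacobian $\det Dw$ is bounded and positive almost everywhere, and
\[
|Dw|^p+|\cof Dw|^p+(\det Dw)^{-a}\in L^1(B_1).
\]
\item[(ii)] $w:w^{-1}(U)\to U$ is a diffeomorphism.
\item[(iii)] Let $\gamma$ be a loop in $w^{-1}(U\setminus Z)$ such that $\pi\circ w\circ\gamma$ has nonzero winding number about $(\frac12,0)$. Then $\gamma$ is not contractible in $\R^3\setminus w^{-1}(Z)$.
\item[(iv)] There are loops $\gamma_+$ and $\gamma_-$ with nonzero linking number such that $\pm w_1>0$ on $\gamma_\pm$.
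\end{enumerate}
\end{lemma}
\begin{proof}
We fix $\beta\in(1-\frac1p,1)$ with $a(2\beta-1)<1$. This is possible because $a(1-\frac2p)<1$.

\emph{Step 1: collapsing the fiber.}
Let $H\subset\C$ be a closed regular hexagon with center $0$ and inradius $1$, and let $N$ be the norm whose unit ball is $H$. Let $\mathcal F$ be the surface obtained from $H\setminus\{|z|<\frac14\}$ by identifying opposite sides. It is a flat torus with a hole, on which $\omega=e^{i\pi/3}$ acts by rotation. We set
\[
g(z)=\min\Big\{1-N(z),\frac{2-|z|}4\Big\},\qquad
h(z)=\Big(\frac{16}7\,g(z)\Big)^{\beta}\frac{\bar z}{|z|}.
\]
The function $g$ is Lipschitz, invariant under $\omega$, and comparable to the distance from $\partial H$. It equals $\frac7{16}$ on $\partial\mathcal F=\{|z|=\frac14\}$. Along each ray it decreases with a slope between $\frac14$ and $1$.

Therefore $h$ is well defined and continuous on $\mathcal F$, and $h(\omega z)=\bar\omega h(z)$. It maps $\partial H$ to $0$. It maps the rest of $\mathcal F$ homeomorphically onto $\mathbb D\setminus\{0\}$, where $\mathbb D$ is the closed unit disc, and it is a diffeomorphism between the boundary circles. In polar coordinates one computes $|\det Dh|=|h|\,\big|\partial_r|h|\big|/r$, and $\det Dh$ has one sign. Hence
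\begin{equation}\label{eqh}
\tfrac1C\,g^{2\beta-1}\le|\det Dh|\le C\,g^{2\beta-1}.
\end{equation}
Moreover $Dh$ is the sum of a bounded matrix and a matrix of rank at most one whose norm is at most $Cg^{\beta-1}$.

\emph{Step 2: a map of the three-sphere.}
Let $M$ be the quotient of $\mathcal F\times\R$ by $(z,t+1)\sim(\omega z,t)$. By Lemma~\ref{lemmatrefoil} we can identify $M$ with $S^3\setminus V$, where $V$ is an open tubular neighborhood of a trefoil knot $k$. For $j\in\mathbb Z$ the formula
\[
Q(z,t)=\big(e^{2\pi ijt-i\pi t/3}\,h(z),\ e^{2\pi it}\big)
\]
defines a continuous map $Q:M\to\mathbb D\times S^1$, which is a diffeomorphism between the boundary tori. A meridian of $k$ has degree one over the circle $t\in\R/\mathbb Z$. We can thus choose $j$ so that $Q$ maps it to a curve which is homotopic to $\{1\}\times S^1$ in the boundary torus.

We regard the target sphere as the unit sphere of $\C^2$, and set $k_0=\{\zeta_2=0\}$ and $V_0=\{|\zeta_2|<\frac12\}$. The map $\zeta\mapsto(2\zeta_1/\sqrt3,\zeta_2/|\zeta_2|)$ identifies $S^3\setminus V_0$ with $\mathbb D\times S^1$, and under this identification $\{1\}\times S^1$ is a meridian of $k_0$. A diffeomorphism between the boundaries of two solid tori which preserves the class of the meridian extends to a diffeomorphism of the solid tori, and the extension can be chosen to preserve the core circles. Hence $Q$ extends to a continuous map $Q:S^3\to S^3$ which maps $\overline V$ diffeomorphically onto $\overline{V_0}$ and $k$ onto $k_0$. It satisfies $Q^{-1}(V_0)=V$.

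The Jacobian of $Q$ has one sign almost everywhere. After a reflection of the source we may assume that it is positive. By Step~1 we have on $M$, in any smooth charts,
\[
|DQ|+|\cof DQ|\le Cg^{\beta-1},\qquad \tfrac1Cg^{2\beta-1}\le\det DQ\le Cg^{2\beta-1}.
\]
The function $g^{-s}$ is integrable for $s<1$. By the choice of $\beta$, therefore, $|DQ|^p+|\cof DQ|^p+(\det DQ)^{-a}$ is integrable. The Jacobian is bounded since $\beta>\frac12$. The map $Q$ is continuous, and locally Lipschitz away from finitely many smooth surfaces, so it belongs to $W^{1,p}$.

\emph{Step 3: passing to $\R^3$.}
We identify $S^3$ with $\R^3\cup\{\infty\}$ by the stereographic projection
\[
y=\frac{(\zeta_2,\operatorname{Re}\zeta_1)}{1-\operatorname{Im}\zeta_1}.
\]
Then $k_0=Z\cup\{\infty\}$, the set $V_0$ is invariant under rotations about $Z$, and $\arg y'=\arg\zeta_2$. By the disc theorem \cite[Ch.~8]{Hirsch1976} there is an orientation-preserving diffeomorphism $\Psi$ of $S^3$ which agrees with $Q^{-1}$ near $\infty$.

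We set $w=Q\circ\Psi$. This map is the identity near $\infty$, and it is a diffeomorphism from $w^{-1}(V_0)$ onto $V_0$. After a dilation of the coordinates, $w(x)=x$ for $|x|\ge1$ and $\{|y|\ge1\}\subset V_0$. For small $\eps$ we then have $U\subset V_0$. This proves (i) and (ii).

\emph{Step 4: topological properties.}
Let $\gamma$ be as in (iii). The set $\pi(\R^3\setminus U)$ is connected and disjoint from $\pi(U)$. It contains both $(\frac12,0)$ and $\pi(\R^3\setminus V_0)$. Hence $\pi\circ w\circ\gamma$ also winds around the points of $\pi(\R^3\setminus V_0)$, and $w\circ\gamma$ is not contractible in $V_0\setminus k_0$. Consequently $\Psi\circ\gamma$ is not contractible in $V\setminus k$. By Lemma~\ref{lemmatrefoil} it is not contractible in $S^3\setminus k$ either. This proves (iii).

To prove (iv) we choose two simple closed curves $b$ and $b'$ in the interior of $\mathcal F$ which cross transversally in exactly one point. The annulus $b'\times[-\frac12,\frac12]$ meets the loop $b\times\{0\}$ transversally in one point. The linking numbers of $b\times\{0\}$ with $b'\times\{\frac12\}$ and with $b'\times\{-\frac12\}$ therefore differ by one, so that one of them is nonzero. The map $Q$ sends $\mathcal F\times\{0\}$ into $\{y_1>0\}$ and $\mathcal F\times\{\pm\frac12\}$ into $\{y_1<0\}$. It suffices to take the preimages of the two linked loops under $\Psi$.
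\end{proof}

\section{Deformations with integrable stress}
\label{secstress}
The results of this section do not use minimality. We first convert integrability of the stress into integrability of the inverse gradient.

\begin{lemma}\label{lemmainterp}
Let $W$ obey (\ref{eqW}--\ref{eqexp}), let $\Omega$ be open and bounded, and let $u\in W^{1,p}(\Omega;\R^3)$ with $I[u]<\infty$. Then there is $q\in(2,3)$ such that
\[
|\cof Du|^q(\det Du)^{1-q}\in L^1_\loc(\Omega\setminus\Sigma(u)).
\]
\end{lemma}
\begin{proof}
We write $b=|\cof Du|$ and $J=\det Du$. By (\ref{eqW0}) the functions $b^m$, $J$ and $DW_0(Du)$ are integrable on $\Omega$. Hence $\theta'(J)\,b$ is locally integrable on $\Omega\setminus\Sigma(u)$. By (\ref{eqtheta}) the same holds for $bJ^{-a-1}$ on the set where $J\le1/c$. On the set where $J>1/c$ this function is bounded by $Cb$. Thus $bJ^{-a-1}\in L^1_\loc(\Omega\setminus\Sigma(u))$.

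We set
\[
\vartheta=\frac{m-1}{a+m}\in(0,1),\qquad q_0=1+(a+1)\vartheta=\vartheta+(1-\vartheta)m.
\]
The inequality $q_0>2$ is equivalent to $a(m-2)>1$, and so holds by (\ref{eqexp}). Young's inequality gives
\[
b^{q_0}J^{1-q_0}=\big(bJ^{-a-1}\big)^\vartheta\big(b^m\big)^{1-\vartheta}\le bJ^{-a-1}+b^m.
\]
Since $(b/J)^qJ\le(b/J)^{q_0}J+J$ for $0\le q\le q_0$, any $q\in(2,\min\{q_0,3\})$ has the required property.
\end{proof}

In the rest of this section we consider maps $u$ such that
\begin{equation}\label{eqclass}
\begin{gathered}
u\in W^{1,p}_\loc(\R^3;\R^3)\text{ with }p>3,\qquad \det Du>0\text{ a.e.},\\
u\text{ is affine outside a ball}.
\end{gathered}
\end{equation}
We apply Ball's global invertibility theorem \cite[Th.~1]{Ball1981} on large balls. It shows that every fiber $u^{-1}(y)$ is a continuum, that almost every fiber is a single point, and that
\begin{equation}\label{eqcov}
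\int_A\psi(u)\det Du\,dx=\int_{u(A)}\psi\,dy
\end{equation}
for all measurable sets $A$ and all measurable functions $\psi\ge0$.

\begin{lemma}\label{lemmafibers}
Let $u$ obey (\ref{eqclass}), let $G\subset\R^3$ be open, and assume that $|\cof Du|^q(\det Du)^{1-q}\in L^1_\loc(G)$ for some $q\in(2,3)$. Let $Y$ be the set of those $y$ for which $u^{-1}(y)$ meets $G$ and has more than one element. Then $\calH^1(Y)=0$.
\end{lemma}
\begin{proof}
We consider the countably many pairs of concentric balls $B\subset\subset B'\subset\subset G$ with rational centers and radii. For each pair we fix $\phi\in C_c^\infty(B')$ with $\phi=1$ on $B$. We define $\Phi(y)=\phi(u^{-1}(y))$ for almost every $y$. The function $\Phi$ is bounded and has compact support.

Let $\xi\in C_c^\infty(\R^3;\R^3)$. The identity
\[
\int\phi\,(\Div\xi)(u)\det Du\,dx=-\int\xi(u)\cdot(\cof Du\,\nabla\phi)\,dx
\]
holds for smooth maps, and by density for $u$. With (\ref{eqcov}) and H\"older's inequality it gives
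\[
\Big|\int\Phi\Div\xi\,dy\Big|\le\|\nabla\phi\|_{L^\infty}
\Big(\int_{\supp\phi}\frac{|\cof Du|^q}{(\det Du)^{q-1}}\,dx\Big)^{1/q}\|\xi\|_{L^{q'}}.
\]
Hence $\Phi\in W^{1,q}(\R^3)$. By the standard density theorem for integrable functions \cite[Sect.~2.4.3]{EvansGariepy1992}, the set
\[
Y_\Phi=\Big\{y:\ \limsup_{\rho\to0}\rho^{q-3}\int_{B(y,\rho)}|\nabla\Phi|^q\,dy'>0\Big\}
\]
has $\calH^{3-q}$-measure zero. Since $3-q<1$, it suffices to show that $Y$ is covered by the sets $Y_\Phi$.

Let $y=u(x_1)=u(x_2)$ with $x_1\in G$ and $x_2\neq x_1$. We choose one of the pairs so that $x_1\in B$ and $x_2\notin\overline{B'}$. We also choose a ball $B''$ around $x_2$ which does not meet $B'$. Then $\Phi=1$ almost everywhere on $u(B)$, and $\Phi=0$ almost everywhere on $u(B'')$.

By Lemma~\ref{lemmaspheres} and Fubini's theorem, for almost every small $s$ the function $\Phi$ takes each of the values $0$ and $1$ on a subset of $\partial B(y,s)$ of positive area. Since $q>2$, Morrey's inequality on this sphere gives
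\[
1\le Cs^{q-2}\int_{\partial B(y,s)}|\nabla\Phi|^q\,d\calH^2
\]
for almost every small $s$. Integrating over $s\in(0,\rho)$, we obtain that $\rho^{3-q}\le C\int_{B(y,\rho)}|\nabla\Phi|^q$ for all small $\rho$. Thus $y\in Y_\Phi$.
\end{proof}

\begin{lemma}[Invertibility over planes]\label{lemmaplanes}
Let $W$ obey (\ref{eqW}--\ref{eqexp}) and let $\Omega$ be open and bounded. Assume that $u$ obeys (\ref{eqclass}), is injective on $\R^3\setminus\Omega$, and has $I[u]<\infty$. If $\calH^{2-3/p}(\Sigma(u))=0$, then for almost every $t$ the map $u$ is a homeomorphism from $u^{-1}(\Pi_t)$ onto $\Pi_t$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemmainterp} we can apply Lemma~\ref{lemmafibers} with $G=\Omega\setminus\Sigma(u)$. The resulting set $Y$ has zero length, so that
\begin{equation}\label{eqgood1}
Y\cap\Pi_t=\emptyset\qquad\text{for almost every }t.
\end{equation}

Next we claim that
\begin{equation}\label{eqgood2}
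\calH^1\big(\Sigma(u)\cap\{u_1=t\}\big)=0\qquad\text{for almost every }t.
\end{equation}
Indeed, $u_1$ is H\"older continuous on $\Omega$ with exponent $1-3/p$. Given $\eta>0$, we cover $\Sigma(u)$ by sets $E_i\subset\Omega$ with $\sum_i(\diam E_i)^{2-3/p}<\eta$. Let $J_i$ be the closed convex hull of $u_1(E_i)$, and set
\[
\lambda_\eta=\sum_i(\diam E_i)\,\chi_{J_i}.
\]
Then $\int_\R\lambda_\eta\,dt\le C\eta$, and $\lambda_\eta(t)$ bounds the one-dimensional Hausdorff content of $\Sigma(u)\cap\{u_1=t\}$. Along a suitable sequence $\eta\to0$ we have $\lambda_\eta\to0$ almost everywhere, which proves (\ref{eqgood2}).

Let $t$ obey (\ref{eqgood1}) and (\ref{eqgood2}), and let $y\in\Pi_t$. Suppose that the continuum $u^{-1}(y)$ is not a single point. Then it has positive length. It does not meet $G$, by (\ref{eqgood1}), and it has at most one point outside $\Omega$. Up to this point it is therefore contained in $\Sigma(u)\cap\{u_1=t\}$, in contradiction to (\ref{eqgood2}).

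Hence $u:u^{-1}(\Pi_t)\to\Pi_t$ is bijective. It is continuous and proper, and therefore a homeomorphism.
\end{proof}

\appendix
\section{Images of balls under Sobolev maps}
The image of a ball under a map which obeys (\ref{eqclass}) need not be open. The following substitute was used in the proof of Lemma~\ref{lemmafibers}.

\begin{lemma}\label{lemmaspheres}
Let $u$ obey (\ref{eqclass}), let $B$ be an open ball, and let $y\in u(B)$. There is $\rho>0$ such that $\calH^2(u(B)\cap\partial B(y,s))>0$ for almost every $s\in(0,\rho)$.
\end{lemma}
\begin{proof}
The function $d=|u-y|$ is continuous and belongs to $W^{1,p}(B)$. It vanishes somewhere in $B$, and it is not constant because $\det Du>0$. Let $\rho>0$ be one of its values.

Let $S$ be the set of those $s\in(0,\rho)$ for which $\calH^2(u(B)\cap\partial B(y,s))=0$. This set is measurable, since $u(B)$ is $\sigma$-compact. By Fubini's theorem the image of $B\cap\{d\in S\}$ is a null set. By (\ref{eqcov}) and the positivity of the Jacobian, $B\cap\{d\in S\}$ is itself a null set.

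We set $\psi(s)=|S\cap(0,s)|$. The chain rule gives $\nabla(\psi\circ d)=\chi_S(d)\nabla d=0$ almost everywhere in $B$. Therefore $\psi\circ d$ is constant on $B$, and $|S|=\psi(\rho)=\psi(0)=0$.
\end{proof}

\section{The fibration of the trefoil}
\label{apptrefoil}
The following facts are classical, see \cite[Ch.~10]{Rolfsen1976} and \cite[\S9]{Milnor1968}. We recall the argument in the form needed in Section~\ref{secconstr}, whose notation we use.

\begin{lemma}\label{lemmatrefoil}
The manifold $M$ is diffeomorphic to the complement in $S^3$ of an open tubular neighborhood $V$ of a trefoil knot $k$, in such a way that a meridian of $k$ has degree one over the circle $t\in\R/\mathbb Z$. The inclusion $V\setminus k\to S^3\setminus k$ is injective on fundamental groups.
\end{lemma}
\begin{proof}
Let $P(z_1,z_2)=z_1^2-z_2^3$ and $k=S^3\cap\{P=0\}$. The group $\C\setminus\{0\}$ acts on $\C^2$ by $(z_1,z_2)\mapsto(\lambda^3z_1,\lambda^2z_2)$, and this action multiplies $P$ by $\lambda^6$. The positive numbers $\lambda$ identify $S^3\setminus k$ with $\{|P|=1\}$. The numbers of modulus one exhibit $\{|P|=1\}$ as the mapping torus of the curve $\{P=1\}$ under the automorphism
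\[
(z_1,z_2)\mapsto(-z_1,e^{2\pi i/3}z_2).
\]
The projection to the circle is $\arg P$, which has degree one on a suitably oriented meridian of $k$.

The Weierstrass function of the hexagonal lattice identifies $\{P=1\}$ with the hexagonal torus minus its origin. The automorphism becomes a rotation by $\pm\pi/3$, and the sign can be changed by a reflection. Removing a disc around the origin corresponds to removing a tubular neighborhood $V$ of $k$. This proves the first assertion.

For the second one it suffices to show that $\pi_1(\partial M)\to\pi_1(M)$ is injective. A loop in $\partial M$ which is contractible in $M$ has degree zero over the circle. It is therefore homotopic in $\partial M$ to a power of $\partial\mathcal F$. The group $\pi_1(\mathcal F)$ is free on two generators and injects into $\pi_1(M)$, and $\partial\mathcal F$ represents the commutator of these generators. Hence the power is zero.
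\end{proof}

\end{document}
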